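\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm,top=2cm,bottom=2cm]{geometry}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\di}{\mathrm d}
\newcommand{\pa}{\partial}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\tV}{\mathtt V}
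\newcommand{\tB}{\mathtt B}
\newcommand{\tM}{\mathtt M}
\newcommand{\tQ}{\mathtt Q}
\newcommand{\bk}{\mathbf k}
\newcommand{\bL}{\boldsymbol\Lambda}
\newcommand{\up}{u^{\mathrm p}}
\newcommand{\ut}{u^{\mathrm t}}
\newcommand{\ub}{u^{\mathrm b}}
\newcommand{\ua}{u^{\mathrm{app}}}
\newcommand{\sw}{\mathsf w}
\newcommand{\sa}{\mathsf a}

\title{\bf\scshape resonant trapping and optimality of the quadratic stability time for 3D gravity-capillary water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
For almost every surface tension, periodic solutions of the three-dimensional gravity-capillary water waves equations of size $\e$ in $H^s$ are known to keep this size for a time of order $\e^{-2}$. We prove that this time scale is optimal. For every transcendental surface tension and every large $s$, we construct smooth solutions of initial size $\e$ whose $H^s$ norm reaches $K\e$ within a time $C\e^{-2}\log K$, for any $2\le K\le\e^{-2}$. In particular, the almost global stability theorem for two-dimensional fluids has no three-dimensional analogue.

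\noindent
The growth is not seen by the formal Birkhoff normal form at any order. It comes from a packet of very short waves that runs along the geodesics of the moving surface. The packet is repeatedly captured by a resonance of the geodesic flow, carried along, and released. We design the surface so that these captures occur essentially without loss.
\end{abstract}

{\footnotesize\noindent{\sc keywords}: Water waves, capillarity, stability time, growth of Sobolev norms, capture into resonance, adiabatic invariants.}

\tableofcontents

\section{Introduction}

How long does a small periodic disturbance of a flat liquid surface remain small? For a two-dimensional fluid with generic surface tension, it does so for longer than any power of the inverse amplitude. In three dimensions the best known time is the square of the inverse amplitude. We show that this difference belongs to the equations and not to the methods.

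We consider an incompressible, irrotational fluid of infinite depth below the graph of $\eta(t,x)$, $x\in\T^2=\R^2/(2\pi\Z)^2$. Let $\psi$ be the trace of the velocity potential on the surface, and $G(\eta)$ the Dirichlet-Neumann operator. With gravity normalized to $1$ and surface tension $\kappa>0$, the equations are \cite{Z,CS}
\begin{equation}\label{WW}
\left\{\begin{aligned}
\pa_t\eta&=G(\eta)\psi,\\
\pa_t\psi&=-\eta-\frac12|\nabla\psi|^2+\frac{(\nabla\eta\cdot\nabla\psi+G(\eta)\psi)^2}{2(1+|\nabla\eta|^2)}
+\kappa\dv\Big(\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}\Big).
\end{aligned}\right.
\end{equation}
The function $\eta$ has zero average and $\psi$ is defined modulo constants. We measure $u=(\eta,\psi)$ in
\[
X^s:=H_0^{s+\frac14}(\T^2;\R)\times\dot H^{s-\frac14}(\T^2;\R),\qquad
\|u\|_s^2:=\sum_{k\ne0}|k|^{2s}\big(|k|^{\frac12}|\eta_k|^2+|k|^{-\frac12}|\psi_k|^2\big).
\]

For almost every $\kappa$ and for large $s$, Ionescu and Pusateri \cite{IP} proved that data of size $\e$ give solutions of size $O(\e)$ up to a time $\e^{-5/3+}$. Feola, Montalto and Murgante \cite[Theorem 1.1]{FMM} reached the quadratic scale. They showed that there is $s_1$ such that, for almost every $\kappa$, every $s\ge s_1$ and small $\e$,
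\begin{equation}\label{FMM}
\|u(0)\|_{s_1}\le\e\quad\Longrightarrow\quad\|u(t)\|_s\le C_s\|u(0)\|_s\quad\text{for }0\le t\le c_s\e^{-2}.
\end{equation}
For a two-dimensional fluid, solutions of size $\e$ in $X^s$ stay of size $O(\e)$ for a time $\e^{-N}$, for any $N$, provided $s$ is large enough. This is due to Berti and Delort \cite{BD} for even data and to Berti, Maspero and Murgante \cite{BMM} in general. Our main result shows that in three dimensions the time in \eqref{FMM} cannot be improved, however large $s$ is.

\begin{theorem}\label{thm:main}
There is $s_0>0$ with the following property. Let $\kappa>0$ be transcendental and let $s\ge s_0$. There are $\e_0,C>0$, depending on $s$ and $\kappa$, such that for every $0<\e\le\e_0$ and every $2\le K\le\e^{-2}$ the system \eqref{WW} has a smooth solution $u$ on an interval $[0,T]$, with
\[
T\le C\e^{-2}\log K,
\]
which satisfies
\begin{equation}\label{main}
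\|u(0)\|_s\le\e,\qquad\|u(T)\|_s\ge K\e,\qquad\sup_{t\in[0,T]}\|u(t)\|_{s-1}\le\e.
\end{equation}
\end{theorem}

Define the stability time $T_{s,K}(\e)$ as the supremum of the times up to which all solutions with $\|u(0)\|_s\le\e$ exist and satisfy $\|u(t)\|_s<K\e$. Theorem \ref{thm:main} and \eqref{FMM} determine its order.

\begin{corollary}
For almost every $\kappa>0$, every large $s$ and every $K>\max(2,C_s)$, the quantity $\e^2\,T_{s,K}(\e)$ stays between two positive constants as $\e\to0$.
\end{corollary}

We add four comments.

\smallskip
\noindent 1. The choice $K=\e^{-2}$ gives solutions that go from size $\e$ to size $\e^{-1}$ in a time $O(\e^{-2}\log\e^{-1})$. Thus the flat surface is Lyapunov unstable in $X^s$. The last bound in \eqref{main} shows that the growth is a transfer to high frequencies.

\smallskip
\noindent 2. The factor $\log K$ is also optimal, for almost every $\kappa$ and large $s$. Indeed, iterating \eqref{FMM} shows that every solution obeying the last bound in \eqref{main} satisfies $\|u(t)\|_s\le C_s^{1+\e^2t/c_s}\|u(0)\|_s$.

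\smallskip
\noindent 3. For transcendental $\kappa$ the distinct linear frequencies are rationally independent (Lemma \ref{lem:indep}). Hence the formal Birkhoff normal form preserves all Sobolev norms, at every order. The instability is not caused by exact resonances among finitely many waves.

\smallskip
\noindent 4. The theorem concerns the time of stability. It does not say that solutions become singular, and it says nothing about typical data.

\medskip
\noindent{\sc Long time stability.}
On $\R^2$, dispersion gives global solutions of \eqref{WW} for small localized data \cite{DIPP}. On tori of any dimension, almost global stability holds for several semilinear Hamiltonian equations, even with small divisors that lose derivatives \cite{BFM}. Theorem \ref{thm:main} shows that the quasilinear part of \eqref{WW} is a true obstruction to such a result. The growth is driven by the symbol of order $3/2$ and size $\e^2$ that is left unchanged at high frequencies in the normal form of \cite{FMM}.

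\medskip
\noindent{\sc Growth of Sobolev norms.}
Arbitrarily large growth from small data was obtained for the cubic Schr\"odinger equation on $\T^2$ in \cite{CKSTT}, by means of a chain of exact resonances. That mechanism was carried over to a class of quasilinear Schr\"odinger equations in \cite{CGIS}. The closest result to ours is due to Langella, Maspero, Murgante and Terracina \cite{LMMT}, who build on \cite{MM}. They treat two-dimensional pure gravity waves with a resonant value of the constant vorticity, where a transport term with variable coefficients drives the growth. As in \cite{MM,LMMT}, our data consist of a few low modes and a small high frequency part, and we argue by a dichotomy: either the norm has already grown, or the solution is under control. The mechanism here is different, since the dispersion is superlinear and the parameters are non-resonant.

\medskip
\noindent{\sc Capture into resonance.}
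Capture into a moving resonance and the adiabatic theory of separatrix crossings are classical; see \cite[Chapter 6]{AKN} and \cite{NV}. The principle that slow periodic changes of a non-ergodic homogeneous system can raise its energy exponentially is due to Gelfreich, Rom-Kedar, Turaev and their collaborators \cite{GRT}; a quantum version is in \cite{Tu}. In those works the time dependence is imposed from outside. Here it must be produced by a small free wave, and only a vanishing fraction of the accelerated packet may be lost.

\medskip
\noindent{\bf Notations.}
We fix $\kappa$ and $s$, and take $\e$ small. The constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $s$ and $\kappa$, but not on $\e$ or $K$. In contrast, \emph{the exponent $C$ in $\e^{\pm C}$ is always an absolute constant}. We write $f=O_*(\alpha)$ if, for every $j$, the derivatives of $f$ of order $j$ are $\lesssim_j\e^{-C_j}\alpha$ with $C_j$ absolute. We use a large integer $M$, depending only on $s$, and set
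\begin{equation}\label{param}
\lambda:=\e^{-M},\qquad N:=8M,\qquad\delta:=\e^{-10}\lambda^{-\frac12},\qquad T_\e:=\e^{-\frac94}.
\end{equation}
Since $M$ is large, a factor $\e^{-C}$ is absorbed by any fixed negative power of $\lambda$. Tori carry their normalized measure, $\langle\cdot\rangle$ denotes the average, and $\{a,b\}=\nabla_\xi a\cdot\nabla_xb-\nabla_xa\cdot\nabla_\xi b$. Finally, $\vartheta\in C_c^\infty((-2,2);[0,1])$ is even and equal to $1$ on $[-1,1]$.

\subsection{Ideas of the proof and outline of the strategy}

Waves of frequency $\lambda\gg1$ travel along the geodesics of the surface with speed of order $\lambda^{1/2}$. For them the surface changes slowly. Our solution is a superposition of three waves.

\smallskip
\noindent{\bf The pump} has size $\e$ and is generated by finitely many modes (Section \ref{sec:pump}). It changes the metric by $O(\e^2)$. For geodesics within an angle $O(\e)$ of the $x_1$ axis, this acts as a pendulum potential of size one. In that region the geodesic flow is integrable up to $O(\e^N)$, with actions $I_1\approx|\xi|$ and $I_2=\e JI_1$, and rotation number $\e\rho(t,J)$. With the pump alone, both actions would be adiabatic invariants.

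\smallskip
\noindent{\bf The trapping wave} has frequencies of order $\e^{-1}$ and the tiny amplitude $\delta$. It opens an island at a resonance $\e\rho=1/l$. A ray inside the island keeps $\rho$ and $I_1(1+\e^2\rho J)$ constant while $J$ moves. If one resonance $\rho_1$ carries the ray from $J_-$ to $J_+$ and another one, $\rho_2$, carries it back, its frequency is multiplied by
\begin{equation}\label{Gamma}
\Gamma:=\frac{1+\e^2\rho_1J_-}{1+\e^2\rho_1J_+}\cdot\frac{1+\e^2\rho_2J_+}{1+\e^2\rho_2J_-}
=1+\e^2(\rho_2-\rho_1)(J_+-J_-)+O(\e^4).
\end{equation}

The main difficulty is that a thin moving island captures only a tiny fraction of the rays it meets, while we need about $\e^{-2}$ consecutive captures. We use two devices. In Section \ref{sec:geo} we design the pump so that each resonance stops, to order $N$, exactly where it must collect or deliver the rays. In Section \ref{sec:trap} we arrange that the island opens and closes during these stops. This is possible because the strength of the resonance is an oscillatory integral, which has stationary points only while the slope of the ray exceeds a threshold.

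\smallskip
\noindent{\bf The packet} has frequency $\lambda$. In Section \ref{sec:adiab} we construct an approximate invariant $F(t,x,\xi)$ of the ray dynamics that follows the whole cycle. Its error is small only in $L^2$, because separatrices are crossed. In Section \ref{sec:growth} we therefore quantize it in the Hilbert-Schmidt norm. This gives an accelerated solution of the linearized equations, and a bootstrap concludes the proof.

\section{Functional Setting}

In this section we state the estimates used to pass from rays to waves. Let $\Op(a)$ be the Weyl quantization on $\T^2$. Its matrix in the basis $e_k=e^{\ii k\cdot x}$ is $\hat a(j-k,\frac{j+k}2)$. We use the classes $S^m=S^m_{1,0}$ and $S^m_{3/4,1/4}$ and their calculus \cite[Chapter 18]{H}. Homogeneous symbols are cut off near $\xi=0$. We set $\Op_\lambda(a):=\Op(a(x,\xi/\lambda))$ and $\|A\|_{\HS}^2:=\sum_k\|Ae_k\|_{L^2}^2$.

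\begin{lemma}\label{lem:HS}
Let $a(x,\xi)$ be supported in $\frac12\le|\xi|\le4\e^{-1}$.

\noindent$(i)$ One has $\big|\lambda^{-2}\|\Op_\lambda(a)\|_{\HS}^2-\|a\|_{L^2}^2\big|\lesssim\e^{-2}\lambda^{-1}\sup|a|\,\sup|\nabla_\xi a|$.

\noindent$(ii)$ Assume in addition that
\begin{equation}\label{symb}
|\pa_{x,\xi}^\alpha a|\lesssim_\alpha\e^{-C_\alpha}\lambda^{|\alpha|/4}\qquad\text{for all }\alpha.
\end{equation}
Let $b_m\in S^m$. Let $\Pi$ be the projector on a set of frequencies $j$ such that $j/\lambda$ is at distance at least $\frac18$ from the $\xi$-support of $a$. Then the operators
\[
\ii[\Op(b_{3/2}),\Op_\lambda(a)]-\Op\big(\{b_{3/2},a(x,\xi/\lambda)\}\big),
\]
\[
[\Op(b_{1/2}),\Op_\lambda(a)],\qquad\Op(b_{-1/2})\Op_\lambda(a),\qquad\Pi\Op_\lambda(a)
\]
have Hilbert-Schmidt norm $\lesssim\e^{-C}\lambda^{3/4}$. Only an absolute number of seminorms of $b_m$ is involved.
\end{lemma}

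\begin{proof}
We have $\|\Op(c)\|_{\HS}^2=\sum_{n\in\Z^2}\sum_{\xi\in\Z^2+n/2}|\hat c(n,\xi)|^2$. Grouping the $n$ by their class modulo $2$ gives four Riemann sums of mesh $\lambda^{-1}$, and $(i)$ follows.

For fixed $r$, the symbol $a(x,\xi/\lambda)$ has seminorms $\lesssim\e^{-C}\lambda^{-r}$ in $S^r_{3/4,1/4}$. In its composition with a symbol in $S^m$, each term gains $3/4$ of an order, and the even terms cancel in commutators. Hence the first three operators have symbols in $S^{r-1/4}_{3/4,1/4}$. Taking $r=\frac14$ and $r=-\frac74$, these symbols are $\lesssim\e^{-C}\lambda^{-1/4}\min(1,\lambda^2|\xi|^{-2})$, which gives the bound. In the last operator only coefficients $\hat a(n,\cdot)$ with $|n|\ge\lambda/4$ occur, and \eqref{symb} with one $x$-derivative suffices.
\end{proof}

\section{Background on the Water Waves Problem}

In this section we reduce the linearized system to a scalar equation and record the arithmetic property of the dispersion relation that we need. We write \eqref{WW} as $\pa_tu=\cX(u)$ and set
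\[
\Lambda(\xi):=\sqrt{|\xi|(1+\kappa|\xi|^2)},\quad
\tM(\xi):=\sqrt{\frac{|\xi|}{\Lambda(\xi)}},\quad
\tB:=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\quad
\tV:=\nabla\psi-\tB\nabla\eta.
\]
The length of a covector on the surface and the principal dispersion relation are
\begin{equation}\label{metric}
|\xi|_\eta^2:=|\xi|^2-\frac{(\nabla\eta\cdot\xi)^2}{1+|\nabla\eta|^2},\qquad h[\eta]:=\sqrt\kappa\,|\xi|_\eta^{3/2}.
\end{equation}

Consider a family of pseudodifferential operators, defined for smooth $u$ that are small in a fixed Sobolev norm. We call it \emph{admissible of order $m$} if it is covariant under translations and its symbol is a smooth function of $u$ with values in $S^m$. By this we mean that each seminorm of the symbol, and of each of its differentials in $u$, is controlled by finitely many derivatives of $u$ and of the increments. Admissibility is preserved by the usual operations of the calculus. We use the following classical facts.

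\begin{itemize}
\item For large $r$, the map $\cX$ is analytic from a neighborhood of $0$ in $X^r$ to $X^{r-3/2}$. Small smooth data give a unique smooth solution, which continues as long as its $X^r$ norm stays small. See \cite{ABZ}, and \cite{IP,FMM} for the periodic setting.
\item $G(\eta)$ is self-adjoint and admissible of order $1$, with principal symbol $(1+|\nabla\eta|^2)^{1/2}|\xi|_\eta$. See \cite{La,AM} and \cite[Appendix A]{FMM}.
\item One has $\di_\eta(G(\eta)\psi)[\zeta]=-G(\eta)(\tB\zeta)-\dv(\tV\zeta)$. See \cite{La}.
\end{itemize}

Along exact solutions we shall use only an absolute number of seminorms. We fix an absolute index $\sigma$ such that $\|u\|_\sigma$ controls all of them, and we set $s_0:=32\sigma$. Expansions of higher order are used only along explicit functions that are bounded in every $X^r$.

\begin{proposition}[Linearized system]\label{prop:lin}
There is a real-linear isomorphism $\cT(u):X^r\to H^r_0(\T^2;\C)$ whose entries, and those of its inverse, are admissible. There are also admissible operators $S(u)=S(u)^*$ of order $\frac32$ and $R(u)=R(u)^\top$ of order $-\frac12$ such that
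\begin{equation}\label{conj}
\big(\cT(u)\,\di\cX(u)+\di\cT(u)[\cX(u)]\big)\cT(u)^{-1}v=-\ii\big(S(u)v+R(u)\bar v\big).
\end{equation}
The operator $S(u)-\Op(h[\eta]+\tV\cdot\xi)$ is admissible of order $\frac12$. Moreover $S(0)=\Lambda(D)$, $R(0)=0$ and $\cT(0)(\eta,\psi)=\tM(D)^{-1}\eta+\ii\tM(D)\psi$.
\end{proposition}

Thus, along a solution $u$, the substitution $v=\cT(u)\dot u$ turns the linearized system $\pa_t\dot u=\di\cX(u)\dot u$ into
\begin{equation}\label{lin}
\ii\pa_tv=S(u)v+R(u)\bar v.
\end{equation}

\begin{proof}
This is the linear version of the reductions in \cite{ABZ,FMM}, performed with symplectic maps. Below, time derivatives of functions of $u$ stand for differentials in the direction $\cX(u)$. Write $\dot u=(\zeta,\dot\psi)$ and $\varpi=\dot\psi-\tB\zeta$. The shape derivative formula gives
\[
\pa_t\zeta=G(\eta)\varpi-\dv(\tV\zeta),\qquad\pa_t\varpi=-\tV\cdot\nabla\varpi-\mathtt P\zeta.
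\]
Here $\mathtt P$ is a self-adjoint differential operator with principal symbol $\kappa(1+|\nabla\eta|^2)^{-1/2}|\xi|_\eta^2$, equal to $1-\kappa\Delta$ at $u=0$. On functions of zero average let
\[
\tQ:=\Op\bigg(\Big(\frac{(1+|\nabla\eta|^2)^{1/2}|\xi|_\eta}{1+\kappa(1+|\nabla\eta|^2)^{-1/2}|\xi|_\eta^2}\Big)^{1/4}\bigg).
\]
It is real, self-adjoint and invertible. Both $\tQ^{-1}G(\eta)\tQ^{-1}$ and $\tQ\mathtt P\tQ$ equal $\Op(h[\eta])$ up to order $\frac12$. Hence $v=\tQ^{-1}\zeta+\ii\tQ\varpi$ solves an equation of the form \eqref{lin}, with $S$ as in the statement and $R$ of order $\frac12$. The changes of unknown are symplectic, so the equation is Hamiltonian. This means that $S=S^*$ and $R=R^\top$.

If $Y=Y^\top$, the exponential $\mathcal E_Y$ of $v\mapsto Y\bar v$ is symplectic. The substitution $v=\mathcal E_Yv'$ therefore preserves this structure. It replaces $R$ by
\begin{equation}\label{newR}
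R+SY+Y\bar S-\ii\pa_tY+\cdots,
\end{equation}
where the omitted terms are at least cubic in $(Y,\pa_tY,R)$. The change of $S$ is at least quadratic in these operators. Every term contains at most one factor $S$ or $R$. We choose $Y$ of order $-1$, with symbol equal to the symbol of $R$ divided by $-2h[\eta]$. Then \eqref{newR} and the change of $S$ have order $-\frac12$.
\end{proof}

\begin{lemma}\label{lem:indep}
If $\kappa$ is transcendental, the distinct values of $\Lambda$ on $\Z^2\setminus\{0\}$ are linearly independent over $\mathbb Q$.
\end{lemma}

\begin{proof}
A nontrivial rational combination of them is an algebraic function of $\kappa$ with algebraic coefficients. It is not identically zero, because $\Lambda(k)$ branches at $\kappa=-|k|^{-2}$. Such a function has only algebraic zeros.
\end{proof}

\section{The Pump Wave}\label{sec:pump}

In this section we construct a family of approximate quasi-periodic solutions and study the linearized system along them.

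Let $L$ be a large odd integer, to be fixed in Section \ref{sec:design} in terms of $N$ only. Set $d:=2N+4$ and
\[
n_i:=(5N)^i\quad(0\le i\le d-2),\qquad n_{d-1}:=L,\qquad n_d:=L^2+1.
\]
Take integers $m_0>2n_d^2$ and $m_{i+1}\ge5Nm_i$. Neither the $n_i$ nor the $m_i$ satisfy a nontrivial linear relation with integer coefficients of modulus at most $2N$. The modes $k_a$ of the pump are indexed by $a=(i,\pm)$, $0\le i\le d$:
\[
k_{0+}:=(m_0,2),\qquad k_{0-}:=(m_0,0),\qquad k_{i\pm}:=(m_i,\pm n_i)\quad(1\le i\le d).
\]
Thus $k_{i+}-k_{i-}=(0,2n_i)$ for all $i$. The only distinct modes of equal length are $k_{i+}$ and $k_{i-}$ with $i\ge1$. For an integer vector $\ell=(\ell_a)$ we write $|\ell|=\sum|\ell_a|$, $\ell\cdot\bk=\sum\ell_ak_a$ and $\ell\cdot\bL=\sum\ell_a\Lambda(k_a)$. The unit vectors are denoted by $\mathbf e_a$.

\subsection{Approximate solutions}

\begin{lemma}[Non-resonance]\label{lem:nonres}
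Let $|\ell|\le N$.
\begin{itemize}
\item[$(a)$] If $(\ell\cdot\bk)_1=0$, then $\ell_{i+}=-\ell_{i-}$ for all $i$.
\item[$(b)$] If $(\ell\cdot\bk)_2=0$ and $\ell\cdot\bL=0$, then $\ell=0$.
\item[$(c)$] If $\ell\cdot\bk\ne0$ and $\ell\cdot\bL=\Lambda(\ell\cdot\bk)$, then $\ell=\mathbf e_a$ for some $a$.
\item[$(d)$] Let $|\ell|\le2$ and $j,k\in\Z^2\setminus\{0\}$. If $j+k=\ell\cdot\bk$ and $\Lambda(j)+\Lambda(k)=\ell\cdot\bL$, then $|\ell|=2$ and $j,k$ are modes of the pump.
\end{itemize}
\end{lemma}

\begin{proof}
Item $(a)$ follows from the choice of the $m_i$. For the other items we use Lemma \ref{lem:indep}. In $(b)$ it gives $\ell=\sum_{i\ge1}c_i(\mathbf e_{i+}-\mathbf e_{i-})$ with $\sum c_in_i=0$, so $\ell=0$.

In $(c)$ it gives $\ell=\mathbf e_a+\sum_{i\ge1}c_i(\mathbf e_{i+}-\mathbf e_{i-})$ and $|\ell\cdot\bk|=|k_a|$. Then $\sum c_in_i$ equals $0$ or $-(k_a)_2$. So either $\ell=\mathbf e_a$, or $a=(i,\pm)$ with $i\ge1$ and $\ell=\mathbf e_{i\mp}$.

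In $(d)$ it gives $\ell=\mathbf e_a+\mathbf e_b$, $|j|=|k_a|$ and $|k|=|k_b|$. If $j\ne k_a$, then $j$ is the reflection of $k_a$ in the line spanned by $w=k_a+k_b$. This reflection changes the first coordinate by $2|k_a\wedge k_b||w_2|/|w|^2\le4n_d^2/w_1<1$, hence not at all. Therefore $w_2=0$. It follows that $\{k_a,k_b\}=\{k_{i+},k_{i-}\}$ for some $i\ge1$, and $j=k_b$.
\end{proof}

For complex amplitudes $Z=(Z_a)$ we put $\mathsf Z_a:=Z_ae^{\ii k_a\cdot x}$.

\begin{lemma}\label{lem:formal}
There are a polynomial $\mathcal U(Z)$ of degree $N$ in $(\mathsf Z,\bar{\mathsf Z})$, with $\mathcal U(0)=0$ and first component $\Re\sum_a\mathsf Z_a+O(|Z|^2)$, and real polynomials in the $|Z_b|^2$,
\[
\omega_a=\Lambda(k_a)+\sum_b\mathsf T(k_a,k_b)|Z_b|^2+O(|Z|^4),
\]
with the following property. If $\dot Z_a=-\ii\omega_aZ_a$, then $\pa_t\mathcal U(Z)-\cX(\mathcal U(Z))$ is a smooth function of $Z$, with values in any $X^r$, that vanishes to order $N+1$ at $0$. Moreover the $m_i$ can be chosen so that the matrix
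\[
\mathsf A_{ij}:=\mathsf T(k_{i+},k_{j+})-\mathsf T(k_{i+},k_{j-}),\qquad1\le i,j\le d,
\]
is invertible.
\end{lemma}

\begin{proof}
In the variable $v=\cT(0)u$, the system reads $\ii\pa_tv_k=\Lambda(k)v_k+\cdots$, $k\ne0$. The Taylor coefficients of the right-hand side in $(v_j,\bar v_j)$ are real. Indeed $\cX$ has real coefficients in $(\eta_j,\psi_j)$, its first component is odd in $\psi$, and its second is even in $\psi$.

We look for $v=\sum c_{\alpha\alpha'}\mathsf Z^\alpha\bar{\mathsf Z}^{\alpha'}$ with real coefficients and linear part $\sum\tM(k_a)^{-1}\mathsf Z_a$, and we proceed by induction on the degree. With $\ell=\alpha-\alpha'$, the unknown $c_{\alpha\alpha'}$ is multiplied by $\ell\cdot\bL-\Lambda(\ell\cdot\bk)$. By Lemma \ref{lem:nonres}$(c)$ this vanishes only if $\ell=\mathbf e_a$. In that case we set $c_{\alpha\alpha'}=0$ and solve for a real coefficient of $\omega_a$.

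At degree three this shows that $\mathsf T(k,k')$ depends only on $k,k',\kappa$, and is invariant under the reflection $x_2\mapsto-x_2$. It is an algebraic function of $\kappa$ with algebraic coefficients. Its only possible singularities for $\kappa\ge0$ are poles at the zeros of the three-wave divisors of $(k,k',k\pm k')$. For $k=k'$ it is the classical Stokes correction \cite{W}:
\[
\mathsf T(k,k)=\Lambda(k)|k|^2\frac{8+\mathsf t+2\mathsf t^2}{16(1+\mathsf t)(1-2\mathsf t)},\qquad\mathsf t=\kappa|k|^2.
\]
It has a pole at $\kappa=1/(2|k|^2)$.

View $\Lambda$ as a function of the length. For $r,r'>0$ one has $\Lambda(r+r')/(r+r')<\Lambda(r)/r$ whenever $\kappa r(r+r')<1$. Hence, if $\kappa=1/(2|k|^2)$ and $r,r'\le|k|$, then $\Lambda(r+r')<\Lambda(r)+\Lambda(r')$ unless $r=r'=|k|$. Also, there are no resonant triads at $\kappa=0$.

Let $\mathsf D_i(\kappa)$ be the leading $i\times i$ minor of $\mathsf A$, with $\mathsf D_0=1$, and assume $\mathsf D_{i-1}\not\equiv0$. Since $\mathsf D_{i-1}$ is analytic at $\kappa=0$, it does not vanish at $\kappa_i:=1/(2|k_{i+}|^2)$ if $m_i$ is large. By the previous paragraph, $\mathsf T(k_{i+},k_{i+})$ is the only coefficient in $\mathsf D_i$ that is singular at $\kappa_i$. So $\mathsf D_i$ has a pole there. By induction $\det\mathsf A\not\equiv0$, and thus $\det\mathsf A\ne0$ for transcendental $\kappa$.
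\end{proof}

For bounded amplitudes $z=(z_a)$, to be chosen in Section \ref{sec:geo}, the \emph{pump} is
\[
\up(t)=(\eta^{\mathrm p},\psi^{\mathrm p}):=\mathcal U(Z(t)),\qquad Z_a(t)=\e z_ae^{-\ii\omega_at}.
\]

\subsection{The linearized system along the pump}

\begin{proposition}[Low norm bound]\label{prop:L2}
Let $u$ be a smooth solution of \eqref{WW} on $[0,T]$, $T\le T_\e$, with $\|u-\up\|_\sigma\le\e^4$. Then every solution of $\pa_t\dot u=\di\cX(u)\dot u$ satisfies
\[
\|\dot u(t)\|_0\lesssim\e^{-1}\|\dot u(t')\|_0\qquad\text{for all }t,t'\in[0,T].
\]
\end{proposition}

\begin{proof}
In \eqref{lin} we expand $S=\Lambda(D)+S_1+O(\e^2)$ and $R=R_1+R_2+O(\e^3)$. The index is the degree in $(Z,\bar Z)$, and the errors have order $\frac32$ and $0$ respectively. By translation covariance, the coefficient of $Z^\alpha\bar Z^{\alpha'}$ in $R$ couples $v_j$ to $\bar v_k$ only if $j+k=\ell\cdot\bk$, where $\ell=\alpha-\alpha'$.

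We substitute $v=\mathcal E_Yv'$ with $Y=Y_1+Y_2$ of the same form. By \eqref{newR}, we remove $R_1$, and then $R_2+S_1Y_1+Y_1\bar S_1$, by dividing their entries by $-(\Lambda(j)+\Lambda(k)-\ell\cdot\bL)$. The nonzero divisors have modulus $\gtrsim|j|^{3/2}$. By Lemma \ref{lem:nonres}$(d)$, zero divisors occur only in degree two and only between modes of the pump. We keep those entries. Since $Y$ gains $\frac32$ derivatives, all the other terms in \eqref{newR} are $O(\e^3)$ on $L^2$. The new $S$ is self-adjoint, so
\begin{equation}\label{en}
\Big|\frac{\di}{\di t}\|v'\|_{L^2}^2\Big|\lesssim\e^2\sum_a|v'_{k_a}|^2+\e^3\|v'\|_{L^2}^2.
\end{equation}

To bound $v'_{k_a}(t)$ we use the symplectic form. It is bounded on $X^0$ and preserved by the linearized flow. Let $\hat Z$ solve the linearization of $\dot Z_a=-\ii\omega_aZ_a$, with $\hat Z(t)=\mathbf e_a$ or $\ii\mathbf e_a$. Then $|\hat Z|\lesssim1+\e^2T_\e\lesssim\e^{-1/4}$ on $[0,T]$. The function $\di\mathcal U(Z)[\hat Z]$ solves the linearized system along $u$ up to $O(\e^{4-1/4})$ in $X^0$. Pairing it with $\dot u$, and setting $\mathsf n:=\sup_{[0,T]}\|v'\|_{L^2}$, we get
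\[
|v'_{k_a}(t)|\lesssim\e^{-1/4}\|v'(t')\|_{L^2}+\e\,\mathsf n.
\]
Now \eqref{en} gives $\mathsf n^2\lesssim\e^{-3/4}\|v'(t')\|_{L^2}^2+\e^{3/4}\mathsf n^2$, and the claim follows.
\end{proof}

From here to the end of Section \ref{sec:trap}, a bound $O(\e^j)$ for a function of $(t,x)$, $(t,x,p)$ or $(t,\theta,J)$ holds with all its derivatives. We write $O(\e^\infty)$ if it holds for every $j$.

\begin{lemma}[Linear waves of frequency $\e^{-1}$]\label{lem:aux}
Let $m\sim\e^{-1}$ be an integer and $k=(-1-m_0,m)$. There are $\mu_m\in\R$ with $|\mu_m|\lesssim\e^{-3/2}$, and $r_m(t,x)=O(\e^{1/4})$, such that the following holds. For every $c\in\C$ with $|c|\le1$ there is $\dot u_{m,c}(t)$ with first component
\[
\Re\big(c\,e^{\ii(k\cdot x-\mu_mt)}(1+r_m(t,x))\big),
\]
which satisfies, for all $t$ and $r\ge0$,
\[
\|\dot u_{m,c}\|_r\lesssim_r\e^{-r-1},\qquad\|\pa_t\dot u_{m,c}-\di\cX(\up)\dot u_{m,c}\|_0\lesssim\e^{N/4-C}.
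\]
\end{lemma}

\begin{proof}
In \eqref{lin} with $u=\up$, we replace $S$ and $R$ by their Taylor polynomials of degree $N$ in $Z$. We try
\[
v=\sum_{|\ell|\le N}\big(c\,v^+_\ell e^{\ii\Theta_\ell}+\overline{c\,v^-_\ell}\,e^{-\ii\Theta_\ell}\big),\qquad
\Theta_\ell=(k+\ell\cdot\bk)\cdot x-(\mu+\ell\cdot\omega)t,\qquad v_0^+=1,
\]
with $\mu$ real and $|\mu-\Lambda(k)|\le\e^{1/8}$. Keeping the harmonics $|\ell|\le N$ gives a linear system for $(v^\pm_\ell)$. Its matrix is Hermitian and has fixed size. It is the diagonal matrix with entries $\Lambda(k+\ell\cdot\bk)\mp(\mu+\ell\cdot\omega)$, plus a perturbation.

Give weight $1$ to the indices $(\ell,+)$ with $(\ell\cdot\bk)_2=0$, and weight $\e^{-1/2}$ to all the others. Each diagonal entry, except that of $(0,+)$, has modulus at least a constant times its weight. For the indices of weight $1$ this follows from Lemma \ref{lem:nonres}$(b)$.

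A monomial of degree $n\ge2$ contributes $O(\e^{n-3/2})$ to the perturbation. Since $h[\eta]$ has no linear term in $\eta$, a monomial of degree one contributes $O(\e^{1/2})$, apart from the transport term $\tV\cdot\xi$. The latter contributes $O(1)$ if it changes $(\ell\cdot\bk)_2$, and $O(\e)$ otherwise. Hence the entry of the perturbation between $\ell$ and $\ell'$, divided by the square roots of the two weights, is $O(\e^{\max(1,|\ell-\ell'|)/4})$.

A Neumann series now solves all the equations except that of $(0,+)$. It gives $|v^\pm_\ell|\lesssim\e^{\max(1,|\ell|)/4}$ for $(\ell,\pm)\ne(0,+)$. The last equation reads $\mu-\Lambda(k)=f(\mu)$, where $f=O(\e^{1/4})$ is continuous. It is real because the matrix is Hermitian. The intermediate value theorem gives a solution $\mu_m$. The discarded terms are $O(\e^{N/4-C})$.

We set $\dot u_{m,c}:=\tM(k)^{-1}\cT(\up)^{-1}v$. The bound on the error follows from \eqref{conj} and Lemma \ref{lem:formal}. The first component has the stated form because $\cT^{-1}$ is admissible and $\cT(0)^{-1}v$ has first component $\tM(D)\Re v$.
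\end{proof}

\section{The Geodesic Flow of the Pump}\label{sec:geo}

In this section we choose the amplitudes $z$. For actions $I=(I_1,I_2)$ with $I_1>0$ we write $J:=I_2/(\e I_1)$. The result is the following.

\begin{proposition}\label{prop:geo}
One can choose $L$ and constants $J_-,J_+,p_*>0$ such that, for every small $\e$, there are amplitudes $z=O(1)$, with $z_{0+}=2z_{0-}=2/m_0$, for which the following holds.

\smallskip
\noindent$(i)$ {\bf Action-angle variables.} There are canonical embeddings $\Phi_t:(\theta,I)\mapsto(x,\xi)$ of $\T^2\times\{I_1>0,\ |J-J_-|<1\}$, homogeneous of degree one in $I$, such that
\begin{gather}
|\xi|_{\eta^{\mathrm p}}\circ\Phi_t=I_1\big(1+\e^2E(t,J)+O(\e^N)\big),\label{AA1}\\
x_1=\theta_1+O(\e),\quad x_2=q+O(\e^2),\quad\xi_1/I_1=1+O(\e^2),\quad\xi_2/\xi_1=\e p+O(\e^2).\label{AA2}
\end{gather}
Here $E=O(1)$ is periodic in $t$ with period $T_0\sim1$. The map $\theta_2\mapsto q(t,\theta_2,J)$ is a diffeomorphism of the circle, and $p=p(t,q,J)\sim1$; both have bounded derivatives. Moreover
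\begin{equation}\label{rho}
\rho(t,J):=\frac{\pa_JE}{1+\e^2(E-J\pa_JE)}\sim1,\qquad\pa_J\rho\sim1,\qquad\frac{\pa q}{\pa\theta_2}=\frac p\rho+O(\e).
\end{equation}

\noindent$(ii)$ {\bf The resonances stop.} There are integers $l_1,l_2\sim\e^{-1}$ and times $0<t_1<t_2<t_3<t_4<T_0$, with gaps $\gtrsim1$, as follows. Let $J_\iota(t)$ solve $\rho(t,J_\iota)=\rho_\iota:=1/(\e l_\iota)$, for $\iota=1,2$. Then the functions
\[
J_1-J_-,\qquad J_1-J_+,\qquad J_2-J_+,\qquad J_2-J_-
\]
vanish with their first $N$ derivatives at $t_1,t_2,t_3,t_4$ respectively. Also $\rho_2-\rho_1\gtrsim1$ and $J_+>J_-$.

\smallskip
\noindent$(iii)$ {\bf Threshold.} Let $J_*$ be the $T_0$-periodic function equal to $J_1$ on $[t_1,t_2]$, to $J_+$ on $[t_2,t_3]$, to $J_2$ on $[t_3,t_4]$, and to $J_-$ elsewhere in $[0,T_0]$. Then $\bar p(t):=\max_qp(t,q,J_*(t))\le\frac54p_*$. If $t\in[0,T_0]$ is at distance at least $\e^{1/4}$ from the $t_i$, then
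\[
\bar p(t)-p_*\gtrsim\e^{1/4}\ \text{ on }[t_1,t_2]\cup[t_3,t_4],\qquad p_*-\bar p(t)\gtrsim\e^{1/4}\ \text{ elsewhere}.
\]
\end{proposition}

By $(ii)$, the factor in \eqref{Gamma} satisfies $\Gamma-1\sim\e^2$.

\subsection{Averaging}

\begin{lemma}\label{lem:avg}
Let $\xi_1>0$, and let $p=\xi_2/(\e\xi_1)$ be bounded. There are homogeneous canonical maps, moving $x$, $\log\xi_1$ and $\xi_2/\xi_1$ by $O(\e^2)$, that transform $|\xi|_{\eta^{\mathrm p}}$ into $\xi_1(1+\e^2\mathsf e(t,x_2,p)+O(\e^N))$. The function $\mathsf e(t,q,p)$ is a polynomial in $\e$, $p$, the $|z_a|^2$, and the real and imaginary parts of
\[
\mathsf z_i:=z_{i+}\overline{z_{i-}}\,e^{\ii(2n_iq-(\omega_{i+}-\omega_{i-})t)},\qquad0\le i\le d.
\]
Up to a constant, $\mathsf e=\frac12p^2-\frac12\sum_im_i^2\Re\mathsf z_i+O(\e)$.
\end{lemma}

\begin{proof}
Let $y=\xi_2/\xi_1$. Let $\mathcal P_j$ be the space of functions $\xi_1f$, with $f$ a homogeneous polynomial of degree $j$ in $(y,\mathsf Z,\bar{\mathsf Z})$. One checks that $\{\mathcal P_j,\mathcal P_{j'}\}\subset\mathcal P_{j+j'-1}+\mathcal P_{j+j'}$. By \eqref{metric},
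\[
|\xi|_{\eta^{\mathrm p}}=\xi_1\Big(1+\tfrac12y^2-\tfrac12\big(\pa_{x_1}\Re\textstyle\sum_a\mathsf Z_a\big)^2+\text{terms of degree}\ge3\Big).
\]
Since $\{\xi_1,\cdot\}=\pa_{x_1}$, the flow of an element of $\mathcal P_j$ removes the monomials of degree $j$ that depend on $x_1$. For $j\ge2$ it creates only terms of higher degree. We do this for $j=2,\dots,N$. All generators are at least quadratic in $(\mathsf Z,\bar{\mathsf Z})$, so their flows move $x$, $\log\xi_1$ and $y$ by $O(\e^2)$. By Lemma \ref{lem:nonres}$(a)$, the remaining monomials are products of $y$, $|Z_a|^2$, $\mathsf Z_{i+}\bar{\mathsf Z}_{i-}$ and their conjugates. The term of degree two is the $x_1$-average of the one displayed above.
\end{proof}

For $b\in\C^d$, $\Delta\in\R^d$ and a small constant $\beta>0$, we choose $z$ such that $z_{0+}=2z_{0-}=2/m_0$ and
\[
-\tfrac12m_i^2z_{i+}\overline{z_{i-}}=\beta b_i,\qquad|z_{i+}|^2-|z_{i-}|^2=\Delta_i\qquad(1\le i\le d).
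\]
The $|z_a|^2$ are continuous functions of $(b,\Delta)$. We shall impose that $\mathsf z_1,\dots,\mathsf z_d$ do not depend on time. By the reflection symmetry of $\mathsf T$, this condition reads
\begin{equation}\label{lock}
0=\e^{-2}(\omega_{i+}-\omega_{i-})=(\mathsf A\Delta)_i+\mathsf c_i+O(\e^2),\qquad1\le i\le d,
\end{equation}
with constants $\mathsf c_i$ independent of $(b,\Delta)$. When \eqref{lock} holds, $\mathsf e$ depends on time only through $\phi:=(\omega_{0+}-\omega_{0-})t$, and $T_0:=2\pi/(\omega_{0+}-\omega_{0-})\sim1$. Up to a constant,
\begin{equation}\label{pend}
\mathsf e(\phi,q,p)=\tfrac12p^2-\cos(2q-\phi)+\beta\sum_{i=1}^d\Re\big(b_ie^{2\ii n_iq}\big)+O(\e).
\end{equation}
For general $(b,\Delta)$ we define $\mathsf e(\phi,q,p)$ by freezing $\mathsf z_1,\dots,\mathsf z_d$ at $t=0$. It depends continuously on $(b,\Delta)$.

Let $E_0$ be a large constant, $p_0(q):=\sqrt{2(E_0+\cos q)}$, $J_-:=\langle p_0\rangle$ and $\rho_0:=\langle p_0^{-1}\rangle^{-1}$. For small $\beta$ and $|J-J_-|<1$, define $E(\phi,J)$ and $p(\phi,q,J)>0$ by $\mathsf e(\phi,q,p)=E$ and $\langle p\rangle=J$. The generating function $I_1x_1+\e I_1\int_0^qp\,\di q'$, with $q=x_2$, gives action-angle variables in which
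\[
\xi_1=I_1,\qquad\theta_1=x_1+O(\e),\qquad\pa_q\theta_2=\pa_Jp=\pa_JE/\pa_p\mathsf e.
\]
At $\e=0$ we have $\pa_JE=\langle p^{-1}\rangle^{-1}$ and $\pa_J^2E=\langle p^{-3}\rangle\langle p^{-1}\rangle^{-3}$. Composing with the maps of Lemma \ref{lem:avg} proves item $(i)$, provided that \eqref{lock} holds.

\subsection{Choice of the amplitudes}\label{sec:design}

\begin{proof}[{\bf Proof of Proposition \ref{prop:geo}}]
It remains to achieve \eqref{lock}, $(ii)$ and $(iii)$. The parameters are chosen in the order $E_0$, $L$, $\beta$, $\e$.

\smallskip
\noindent{\bf Step 1: first order in $\beta$.}
Let $c_j(n):=\langle p_0^{-j}e^{\ii nq}\rangle/\langle p_0^{-j}\rangle$. These numbers are real and decay exponentially in $n$. As $E_0\to\infty$, $c_j(n)$ is asymptotic to $\binom{-j/2}{n}(2E_0)^{-n}$. Since $\binom{-3/2}n=(2n+1)\binom{-1/2}n$, we can fix $E_0$ so that $c_3(n_i)\ne c_1(n_i)$ for $1\le i\le d-2$.

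Let $J^\rho(\phi)$ be the action at which the function \eqref{rho} takes the value $\rho$. Let $\mathcal K(\phi,J)$ be the value of $\frac12\max_qp^2$ for the pendulum \eqref{pend} at $\e=0$, that is, its energy minus the minimum of its potential. At $\e=0$, variations $E'$ of the energy and $U'$ of the potential change $J$ by $\langle(E'-U')p^{-1}\rangle$, and change $1/\rho$ by $-\langle(E'-U')p^{-3}\rangle$. Therefore, for bounded $b,\varrho,j$, and with $J':=\pa_\rho J^\rho$ at the unperturbed point,
\begin{align}
\frac{J^{\rho_0+\beta\varrho}(\phi)-J_-}\beta&=J'\varrho+\rho_0^{-1}\sum_{i=1}^d\big(c_3(n_i)-c_1(n_i)\big)\Re\big(b_ie^{\ii n_i\phi}\big)+O(\beta)+O_\beta(\e),\label{exp1}\\
\frac{\mathcal K(\phi,J_-+\beta j)-E_0-1}\beta&=\rho_0j+\sum_{i=1}^d\big(c_1(n_i)-1\big)\Re\big(b_ie^{\ii n_i\phi}\big)+O(\beta).\label{exp2}
\end{align}
The two high harmonics $n_{d-1},n_d$ contribute to \eqref{exp2} at order one, but their contribution to \eqref{exp1} is exponentially small in $L$. We use them for $(iii)$, and we use the low harmonics for $(ii)$.

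\smallskip
\noindent{\bf Step 2: the threshold.}
Fix $b_{d-1}$ and $b_d$ so that their contribution to \eqref{exp2} is
\[
\mathcal Q(\phi):=\cos L\phi-\cos L'\phi,\qquad L':=L^2+1.
\]
Write $\mathcal Q=\cos X+\cos Y$, with $(X,Y)=(L\phi,L'\phi+\pi)\in\T^2$. Since $L$ is odd and prime to $L'$, this point runs once through the curve $L'X-LY\equiv\pi$. Near the origin the curve consists of parallel segments at distances $\mathsf d,3\mathsf d,\dots$ on each side, where $\mathsf d:=\pi(L^2+L'^2)^{-1/2}$. Let $\mathcal Q_*:=2-2\mathsf d^2$. After a dilation by $1/\mathsf d$, the set $\{\cos X+\cos Y\ge\mathcal Q_*\}$ tends smoothly to the disc of radius $2$ as $L\to\infty$. So exactly two segments cross it, and they do so transversally.

Hence $\{\mathcal Q>\mathcal Q_*\}$ consists of two intervals. Their four endpoints are at least $cL^{-4}$ apart, with $c>0$ absolute. They lie within $O(L^{-1})$ of $\pi$, because $\phi\equiv Y-LX-\pi$. Moreover $|\mathcal Q'|\ge c$ wherever $|\mathcal Q-\mathcal Q_*|\le L^{-5}$. It follows that:
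\begin{itemize}
\item[$(\star)$] every function within $L^{-5}$ of $\mathcal Q-\mathcal Q_*$ in $C^1$ has exactly four zeros. They are uniformly transversal and lie within $O(L^{-5})$ of those of $\mathcal Q-\mathcal Q_*$, and the signs between them are the same.
\end{itemize}
We define $p_*$ by $\frac12p_*^2=E_0+1+\beta\mathcal Q_*$.

\smallskip
\noindent{\bf Step 3: Hermite interpolation.}
The real trigonometric polynomials with frequencies $n_1,\dots,n_{d-2}$ form the kernel of a differential operator with constant coefficients, of order $4(N+1)$. So one can prescribe their derivatives of order $0,\dots,N$ at any four distinct points that are close enough to each other. By divided differences, the solution operator has norm at most $L^{C_N}$ for points as in $(\star)$, where $C_N$ depends only on $N$.

Set $\gamma:=L^{-C_N-7}$ and $J_+:=J_-+\beta\gamma$. Choose $l_1,l_2$ so that $\rho_1=\rho_0+O(\e)$ and $\rho_2=\rho_0+\beta\gamma+O(\e)$. Let $b':=(b_1,\dots,b_{d-2})$ vary in the ball $|b'|\le L^{-6}$. By \eqref{exp2}, property $(\star)$ applies to the two functions $\beta^{-1}(\mathcal K(\cdot,J_\pm)-\frac12p_*^2)$. Let $\phi_1,\phi_4$ be the first and fourth zeros in $(0,2\pi)$ for $J_-$. Let $\phi_2,\phi_3$ be the second and third zeros for $J_+$. These points depend continuously on $b'$.

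By \eqref{exp1}, the conditions in $(ii)$ at the points $\phi_i$ form a Hermite problem for the low harmonics. Its data are $O(\gamma)$, plus terms that are exponentially small in $L$, plus $O(\beta)+O_\beta(\e)$. They depend continuously on $(b',\Delta)$. So these conditions, together with \eqref{lock}, say that $(b',\Delta)$ is a fixed point of a continuous map. With our order of parameters, this map sends
\[
\{|b'|\le L^{-6}\}\times\{|\Delta+\mathsf A^{-1}\mathsf c|\le1\}
\]
into itself. Brouwer's theorem gives a fixed point. This proves \eqref{lock} and $(ii)$, with $t_i:=T_0\phi_i/2\pi$.

Finally, \eqref{exp1} shows that $\beta^{-1}(J_*-J_-)$ is $O(L^{-6})$ in $C^1$, as a function of $\phi$. So $(\star)$ applies to $\beta^{-1}(\mathcal K(\phi,J_*(\phi))-\frac12p_*^2)$, and its four zeros are the $\phi_i$. Since $\frac12\bar p^2$ differs from $\mathcal K(\phi,J_*(\phi))$ by at most a constant times $\e$, item $(iii)$ follows.
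\end{proof}

\section{The Trapping Wave}\label{sec:trap}

In this section we construct a linear wave that opens the two resonances only while they are needed.

Let $\tau:=\e^{1/4}$. The \emph{trapping intervals} are $[t_1-\tau,t_2+\tau]$, $[t_3-\tau,t_4+\tau]$ and their translates by $T_0\Z$. On them we write $\iota=1$ or $\iota=2$ respectively, and $l=l_\iota$. Their \emph{cores} are $[t_1+\tau,t_2-\tau]$, $[t_3+\tau,t_4-\tau]$ and their translates. The closed intervals between the trapping intervals are called \emph{free}. Since $\tau^N=\lambda^{-2}$, Proposition \ref{prop:geo}$(ii)$ gives
\begin{equation}\label{flat}
|J_\iota-J_*|\lesssim\lambda^{-2}\ \text{ on a trapping interval},\qquad|\pa_tJ_\iota|\lesssim\lambda^{-2}\ \text{ within $3\tau$ of its endpoints}.
\end{equation}

Let $\mathcal M:=\{m\in\Z:\frac1{2p_*}\le\e m\le\frac1{p_*}\}$. For $|c_m|\le1$ we define the \emph{trapping wave} and its effect on the rays by
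\[
\ut=(\zeta,\psi^{\mathrm t}):=\sum_{m\in\mathcal M}\dot u_{m,c_m},\qquad
W(t,\theta,I):=\big(\di h[\eta^{\mathrm p}]\zeta\big)\circ\Phi_t.
\]
The \emph{resonant part} of a function $f=\sum_{\nu\in\Z^2}\hat f_\nu(t,I)e^{\ii\nu\cdot\theta}$ is
\[
f^{\mathrm{res}}:=\sum_\nu\vartheta_\nu\hat f_\nu e^{\ii\nu\cdot\theta},\qquad\vartheta_\nu:=\vartheta\big(\e^{-2}(\nu_1+\e\rho(t,J)\nu_2)\big).
\]
Note that if $\nu\ne0$ and $\vartheta_\nu\ne0$, then $\nu_1\ne0$ and $|\nu_2+\nu_1/(\e\rho)|\lesssim\e$.

\begin{proposition}\label{prop:trap}
Let $|J-J_*(t)|\le\e^3$. On the free intervals, $W^{\mathrm{res}}=\hat W_0+I_1^{3/2}O(\e^\infty)$. On a trapping interval,
\[
W^{\mathrm{res}}=\hat W_0+I_1^{3/2}\Big(\Re\big(w(t,J)e^{\ii(l\theta_2-\theta_1)}\big)+O(\e^\infty)\Big),
\]
where $w=O_*(1)$, and $w=O(\e^\infty)$ at the endpoints. Moreover the $c_m$ can be chosen so that
\begin{equation}\label{wlow}
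|w(t,J_*(t))|\ge\e^9\qquad\text{for all $t\in[0,T_\e]$ in the cores}.
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1: form of $W$.} For $\xi=\xi_1(1,\e p)$, formula \eqref{metric} gives
\[
\di h[\eta^{\mathrm p}]\zeta=-\tfrac32\sqrt\kappa\,\xi_1^{3/2}\Big(\big(\pa_1\eta^{\mathrm p}+O(\e^2)\big)(\pa_1\zeta+\e p\,\pa_2\zeta)+O(\e^3)\cdot\nabla\zeta\Big).
\]
We insert Lemma \ref{lem:aux} and \eqref{AA2}. Since $mx_2=mq+O(\e)$, we find
\[
W=\e I_1^{3/2}\Re\sum_{m\in\mathcal M}c_me^{-\ii\mu_mt}e^{\ii mq}a_m(t,\theta,J),\qquad a_m=O(1).
\]
The coefficient of $e^{-\ii\theta_1}$ in $a_m$ is
\begin{equation}\label{am}
\tfrac34\sqrt\kappa\,m_0(\e mp-1-m_0)\,\mathsf f+O(\e^{1/4}),\qquad
\mathsf f:=z_{0+}e^{\ii(2q-\omega_{0+}t)}+z_{0-}e^{-\ii\omega_{0-}t},
\end{equation}
and $|\mathsf f|\ge1/m_0$.

\smallskip
\noindent{\bf Step 2: non-stationary phase.} Let $\nu\ne0$ with $\vartheta_\nu\ne0$. The $\nu$-th coefficient of $e^{\ii mq}a_m$ is an integral with phase $mq-\nu_2\theta_2$. By \eqref{rho}, the $\theta_2$-derivative of this phase is
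\[
(\e\rho)^{-1}\big(\e mp+\nu_1+O(\e)\big),\qquad\text{where }0<\e mp\le p/p_*\le\tfrac43.
\]
Its higher derivatives are $O(\e^{-1})$. If $\nu_1\ne-1$, the first derivative has modulus $\gtrsim|\nu_1|/\e$. If $\nu_1=-1$ and $t$ is in a free interval, it has modulus $\gtrsim\e^{-3/4}$, by Proposition \ref{prop:geo}$(iii)$. In both cases each integration by parts gains at least $\e^{1/2}/|\nu_1|$, so these terms add up to $O(\e^\infty)$.

On a trapping interval we have $|\e l\rho-1|\lesssim\e^3$. The only remaining index is then $\nu=(-1,l)$, and $\vartheta_\nu=1$. This gives the stated formulas, with
\[
w=\e\sum_{m\in\mathcal M}c_me^{-\ii\mu_mt}w_m,\qquad w_m:=\text{the $(-1,l)$ coefficient of }e^{\ii mq}a_m.
\]

\smallskip
\noindent{\bf Step 3: a lower bound in mean square.} Let $t$ be in a core and $J=J_*(t)$. We write $w_m$ as an integral in $q$. Its phase has derivative
\begin{equation}\label{phase}
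\pa_q(mq-l\theta_2)=\e^{-1}\big(\e m-p^{-1}\big)+O(1).
\end{equation}
After one integration by parts, the factor $\e mp-1$ in \eqref{am} contributes an amplitude $O(\e)$. Thus
\[
w_m=\big\langle e^{\ii mq}e^{-\ii l\theta_2(q)}\big(g(q)+g_m(q)\big)\big\rangle,
\]
where $g=O(1)$ does not depend on $m$, $|g|\gtrsim1$, and $g_m=O(\e^{1/4})$. We expand $g_m$ in a Fourier series and apply Parseval's identity to $e^{-\ii l\theta_2}$. This shows that the contribution of $g_m$ is $O(\e^{1/4})$ in $\ell^2(\mathcal M)$.

By Proposition \ref{prop:geo}$(iii)$, there is a bump function $\varphi(q)\ge0$, of height one and width $\sim\e^{1/4}$, on whose support $p-p_*\gtrsim\e^{1/4}$. On this support \eqref{phase} has modulus $\gtrsim\e^{-3/4}$ for all integers $m\notin\mathcal M$. So the coefficients $\langle e^{\ii mq}e^{-\ii l\theta_2}\varphi g\rangle$ with $m\notin\mathcal M$ are $O(\e^\infty)$ in $\ell^2$. Parseval's identity and the Cauchy-Schwarz inequality now give
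\[
\e^{1/4}\lesssim\langle\varphi|g|^2\rangle\lesssim\e^{1/8}\Big(\sum_{m\in\mathcal M}\big|\langle e^{\ii mq}e^{-\ii l\theta_2}g\rangle\big|^2\Big)^{1/2}+O(\e^\infty).
\]
Therefore $\|(w_m)\|_{\ell^2(\mathcal M)}\gtrsim\e^{1/8}$. In particular $\max_m\e|w_m|\ge\e^2$.

\smallskip
\noindent{\bf Step 4: choice of the coefficients.} Take the $c_m$ independent and uniformly distributed in the unit disc. For a fixed $t$ in a core, Step 3 shows that $|w(t,J_*(t))|\le2\e^9$ with probability at most $4\e^{14}$. The time derivative of $w(t,J_*(t))$ is $\lesssim\e^{-3/2}$. So it suffices to exclude this event on a grid of mesh $\e^{11}$. The grid has $\lesssim\e^{-11-9/4}$ points, and hence \eqref{wlow} holds with positive probability.
\end{proof}

We fix such coefficients and set $\ua:=\up+\delta\ut$. By Lemmas \ref{lem:formal} and \ref{lem:aux}, and by \eqref{param},
\begin{equation}\label{app}
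\|\delta\ut\|_r\lesssim_r\e^{-r-12}\lambda^{-1/2},\qquad\|\pa_t\ua-\cX(\ua)\|_0\lesssim\e^{-C}\lambda^{-1}.
\end{equation}

\section{An Approximate Invariant of the Ray Dynamics}\label{sec:adiab}

In this section we construct a function on phase space that is transported through $n$ cycles. Frequencies are measured in units of $\lambda$.

\begin{proposition}\label{prop:F}
Let $T=nT_0\le T_\e$ with $\Gamma^n\le\e^{-1}$. Let $\ub(t)$ be smooth, with $\|\ub-\ua\|_\sigma\le\lambda^{-7/8}$ on $[0,T]$, and set
\[
H:=\lambda^{1/2}h[\eta^{\mathrm b}]+\tV(\ub)\cdot\xi.
\]
There is a real function $F(t,x,\xi)$, piecewise smooth in $t\in[0,T]$ with $4n$ jumps, such that:
\begin{itemize}
\item[$(a)$] $F(t)$ is supported in $\frac12\le|\xi|\le4\e^{-1}$ and satisfies \eqref{symb}.
\item[$(b)$] $F(0)$ is supported in $1\le|\xi|\le2$, and $F(T)$ in $\Gamma^n\le|\xi|\le2\Gamma^n$. Both have $L^2$ norm $\lambda^{-1/8}$.
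\item[$(c)$] The error $\mathcal R:=\pa_tF+\{H,F\}$ and each jump of $F$ have $L^2$ norm $\lesssim\e^5\lambda^{-1/8}$. Moreover $|\mathcal R|+\lambda^{-1/4}|\nabla_\xi\mathcal R|\lesssim\e^{-C}$.
\end{itemize}
\end{proposition}

We fix $\chi\in C_c^\infty((1,2);\R)$ with $2\|\chi\|_{L^2}^4=1$, and we work in the region $\frac14\le I_1\le8\e^{-1}$.

\subsection{Resonant normal form}

Since $\Phi_t$ is homogeneous, it transforms $H$ into $H\circ\Phi_t-\xi\cdot\pa_tx$. By \eqref{AA1} and Taylor's formula, this equals $\lambda^{1/2}\cH+\cW$ up to an error $\lesssim\e^{-C}\lambda^{-3/8}$ in $C^2_{\theta,I}$, where
\[
\cH(t,I):=\sqrt\kappa\,I_1^{3/2}(1+\e^2E)^{3/2},\qquad\cW:=\e^{-10}W+\xi\cdot\big(\tV(\up)-\pa_tx\big)=O_*(1).
\]
The last term of $\cW$ is $I_1$ times a function of $(t,\theta,J)$ with bounded derivatives. Since nonzero resonant indices have $|\nu|\gtrsim\e^{-1}$, its resonant part equals its average up to $O(\e^\infty)$.

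We have $\nu\cdot\nabla_I\cH=(\nu_1+\e\rho\nu_2)\,\pa_{I_1}\cH$. Let $\Psi_t$ be the time one flow of
\[
\lambda^{-1/2}\sum_\nu\frac{(1-\vartheta_\nu)\hat\cW_\nu}{\ii\,\nu\cdot\nabla_I\cH}\,e^{\ii\nu\cdot\theta}=O_*(\lambda^{-1/2}).
\]
It replaces $\cW$ by $\cW^{\mathrm{res}}+O_*(\lambda^{-1/2})$. By Proposition \ref{prop:trap}, in the coordinates $\Phi_t\circ\Psi_t$ and for $|J-J_*(t)|\le\e^3$, the Hamiltonian is $H_0+\mathcal E$, with
\begin{equation}\label{H0}
H_0=\lambda^{1/2}\cH(t,I)+\hat\cW_0(t,I)+\e^{-10}I_1^{3/2}\Re\big(we^{\ii(l\theta_2-\theta_1)}\big),\qquad\|\mathcal E\|_{C^2}\lesssim\e^{-C}\lambda^{-3/8}.
\end{equation}
The last term of $H_0$ is absent on the free intervals.

\subsection{Capture, transport and release}

Fix a trapping interval. We introduce the canonical pairs $(\theta_1,r)$ and $(Q,P)$ by
\[
Q=l\theta_2-\theta_1,\qquad I_1=r-P,\qquad I_2=lP.
\]
Then $r=I_1(1+\e^2\rho_\iota J)$ is conserved by $H_0$, and we treat it as a parameter. The derivative $\pa_P\cH=(\e l\rho-1)\pa_{I_1}\cH$ vanishes at
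\[
P_*(t,r):=\frac{\e J_\iota(t)\,r}{l+\e J_\iota(t)},\qquad\text{and}\qquad\mathsf m(t,r):=\pa_P^2\cH|_{P=P_*}\sim r^{-1/2}\e^{-2}.
\]
Let $y:=\lambda^{1/4}(P-P_*)$, and let $\sw(t,r)$ be the value of $\e^{-10}I_1^{3/2}w$ at $P=P_*$. We expand \eqref{H0} at $P_*$, for $|y|\le\e^{-C}$. On functions of $(t,r,Q,y)$ that are $O_*(1)$, the operator $\pa_t+\{H_0,\cdot\}$ becomes
\begin{equation}\label{Liou}
\pa_t+\lambda^{1/4}\big\{\tfrac12\mathsf my^2+\Re(\sw e^{\ii Q})+Q\,\pa_tP_*,\ \cdot\,\big\}+\{e_1,\cdot\}+O_*(\lambda^{-1/4}).
\end{equation}
From here to the end of this subsection, brackets are taken in $(Q,y)$. The function $e_1=O_*(1)$ is $\frac16y^3\pa_P^3\cH+y\,\pa_P(H_0-\lambda^{1/2}\cH)$, with the derivatives evaluated at $P_*$.

The term $Q\,\pa_tP_*$ is not periodic, so we modify it. On the core, \eqref{wlow} gives $|\sw|\gtrsim\e^{-1}$, while $|\pa_tP_*|\lesssim1$. There we let $Q_0(t,r)$ be the minimum point of $\Re(\sw e^{\ii Q})$. Let $\vartheta_1(t)=O_*(1)$ be a cutoff supported in the core, equal to $1$ at distance at least $3\tau$ from the endpoints of the trapping interval. Let $\mathsf s$ be smooth and $2\pi$-periodic, with $\mathsf s(x)=x$ for $|x|\le1$ and $\mathsf s(x)=0$ for $2\le|x|\le\pi$. We set
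\[
e:=\tfrac12\mathsf my^2+\cV,\qquad\cV:=\Re(\sw e^{\ii Q})+\vartheta_1\,\pa_tP_*\;\mathsf s(Q-Q_0).
\]
At every time, $\cV$ is $|\sw|$ times a $C^3$-small perturbation of a translated cosine, and $\max\cV=|\sw|$.

\begin{lemma}[Adiabatic invariant across the separatrix]\label{lem:adiab}
Let $\frac12\le\tilde\sa\le2\e^{-1}$. There is $f(t,r,Q,y)=O_*(1)$, supported in $|y|\le\e^{-C}$, such that
\[
\mathcal D:=\pa_tf+\{\lambda^{1/4}e+e_1,f\}=O_*(1),\qquad\|\mathcal D\|_{L^2(\di Q\,\di y)}\lesssim\e^6.
\]
On the core, $f$ is supported in $|Q-Q_0|\le1$. At both endpoints of the trapping interval, $|f-\chi(l\tilde\sa|y|)|\lesssim\e^{-C}\lambda^{-1/4}$.
\end{lemma}

\begin{proof}
Define the normalized area of $\{e\le\mathsf E\}$ and the corresponding profile by
\[
A(t,r,\mathsf E):=\frac1{2\pi}\int_0^{2\pi}\sqrt{2(\mathsf E-\cV)_+/\mathsf m}\;\di Q,\qquad\mathsf g(t,r,\mathsf E):=\chi(l\tilde\sa A).
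\]
For $\mathsf E\ge\min\cV$ we have $2(\mathsf E-\max\cV)\le\mathsf mA^2\le2(\mathsf E-\min\cV)$. Hence $\e^C\le\mathsf E-\min\cV\le\e^{-C}$ on the support of $\mathsf g$. The only critical value of $e$ that can come close to this support is therefore $|\sw|$, and this requires $|\sw|\ge\e^C$. In that case the maximum of $\cV$ is nondegenerate, and for $|\mathsf E-|\sw||\le\frac12$
\begin{equation}\label{log}
|\pa_tA|+|\pa_{\mathsf E}A|\lesssim\e^{-C}\big|\log|\mathsf E-|\sw||\big|.
\end{equation}

\smallskip
\noindent{\bf The separatrix layer.} Let $\varsigma:=\e^{C_0}$, where $C_0$ is a large absolute constant. We make the profile constant near the separatrix by setting
\[
\tilde{\mathsf g}:=\mathsf g+\vartheta\Big(\frac{\mathsf E-|\sw|}\varsigma\Big)\big(\mathsf g(t,r,|\sw|+\varsigma)-\mathsf g\big),\qquad f_0:=\tilde{\mathsf g}(t,r,e).
\]
We also set
\[
\mathcal D_0:=\pa_tf_0+\{e_1,f_0\},\qquad\mathcal D_1:=\Big(1-\vartheta\Big(\frac{e-|\sw|}{2\varsigma}\Big)\Big)\mathcal D_0.
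\]
The difference $\mathcal D_0-\mathcal D_1$ is supported in the layer $|e-|\sw||\le4\varsigma$. By \eqref{log}, this layer has area $\lesssim\e^{-C}\varsigma$, and $|\mathcal D_0|\lesssim\e^{-C}$ on it. Here $C$ does not depend on $C_0$. We fix $C_0$ so that $\|\mathcal D_0-\mathcal D_1\|_{L^2}\lesssim\e^6$.

\smallskip
\noindent{\bf Away from the separatrix.} Consider the level curves of $e$ in the support of $f_0$ with $|e-|\sw||\ge\varsigma$. They are closed, they have length at most $\e^{-C}$, and $|\nabla e|\ge\e^C$ on them. Each can be cut into at most $\e^{-C}$ arcs, on each of which $|\pa_ye|\ge\e^C$ or $|\pa_Qe|\ge\e^C$. The travel time along such an arc is $\int\di Q/\pa_ye$ or $-\int\di y/\pa_Qe$. It follows that the period $\mathsf p$, its inverse, the area $A$, and the flow $\varphi^{t'}$ of $e$ for $0\le t'\le\mathsf p$ are all $O_*(1)$ there. In particular $f_0=O_*(1)$.

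We claim that $\mathcal D_1$ has zero time average on each closed orbit of $e$. This is clear for the term $\{e_1,f_0\}$, which is $\{e,e_1\}$ times a function of $e$. For the other term, note that $f_0=\chi(l\tilde\sa A(t,r,e))$ on the support of $\mathcal D_1$. We have
\[
4\pi\,\pa_{\mathsf E}A=\oint\di t',\qquad4\pi\,\pa_tA=-\oint\pa_te\;\di t',
\]
with integrals over the whole level set. So $\pa_t(A(t,r,e))$ has zero average on that set. The level set is either one orbit, or two orbits exchanged by $y\mapsto-y$. Since $\pa_te$ is even in $y$, the claim follows.

Consequently the function
\[
f_1:=-\frac1{\mathsf p}\int_0^{\mathsf p}t'\,\mathcal D_1\circ\varphi^{t'}\,\di t'=O_*(1)
\]
solves $\{e,f_1\}=-\mathcal D_1$. With $f:=f_0+\lambda^{-1/4}f_1$ we get $\mathcal D=\mathcal D_0-\mathcal D_1+O_*(\lambda^{-1/4})$, as required.

\smallskip
\noindent{\bf Support and endpoints.} On the core, a level set that reaches $|Q-Q_0|=\frac12$ has $A\gtrsim\sqrt{|\sw|/\mathsf m}\gtrsim\e^{1/2}$. On the support of $\mathsf g$ we have $A\lesssim\e$. This gives the support property. At the endpoints $\sw=O(\e^\infty)$ and $\vartheta_1=0$. Hence $A(t,r,e)=|y|+O(\e^\infty)$ near the support of $f$.
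\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{prop:F}}]
We define $F$ in the coordinates $(\theta,I)$ of \eqref{H0}. On a free interval $J_*$ is constant, and we take
\begin{equation}\label{Ffree}
F:=\chi(I_1/\sa)\,\chi\big(\sa\lambda^{1/4}|I_2-\e J_*I_1|\big).
\end{equation}
The constant $\sa$ depends on the interval, and $\sa=1$ at $t=0$. This function commutes with $H_0$ and has $L^2$ norm $\lambda^{-1/8}$.

Consider the next trapping interval, in which $J_*$ goes from $J_{\rm in}$ to $J_{\rm out}$. There we take
\[
F:=\chi(r/\tilde\sa)\,f,\qquad\tilde\sa:=(1+\e^2\rho_\iota J_{\rm in})\,\sa,
\]
with $f$ given by Lemma \ref{lem:adiab}. By \eqref{flat} and the support property of $f$, replacing the leading Hamiltonian in \eqref{Liou} by $e$ changes the result by $\lesssim\e^{-C}\lambda^{-1}$, and the same holds for its derivatives in $(r,Q,y)$. Since $\di P=\lambda^{-1/4}\di y$, the lemma gives
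\[
\|\pa_tF+\{H_0,F\}\|_{L^2}\lesssim\e^5\lambda^{-1/8}.
\]
On the following free interval we use \eqref{Ffree} with the new constant $\sa:=\tilde\sa/(1+\e^2\rho_\iota J_{\rm out})$.

On the support of $F$ we have
\[
I_2-\e J_\iota I_1=l(1+\e^2\rho_\iota J_\iota)(P-P_*),\qquad|r-(1+\e^2\rho_\iota J_\iota)I_1|\lesssim\e^{-C}\lambda^{-1/4}.
\]
Together with \eqref{flat} and Lemma \ref{lem:adiab}, this shows that the jumps of $F$ are $\lesssim\e^{-C}\lambda^{-1/4}$ pointwise. Also $|\{\mathcal E,F\}|\lesssim\e^{-C}\lambda^{-1/8}$, by \eqref{H0}. The support of $F$ lies in $|J-J_*|<\e^3$ and has measure $\lesssim\e^{-C}\lambda^{-1/4}$. So these terms also satisfy the $L^2$ bound in $(c)$.

Each derivative in $(\theta,I)$ costs at most $\e^{-C}\lambda^{1/4}$. The map $\Phi_t\circ\Psi_t$ preserves volume, and both it and its inverse are $O_*(1)$. This gives \eqref{symb} and the pointwise bounds in $(c)$. Finally, over one period $\sa$ is multiplied by the factor $\Gamma$ of \eqref{Gamma}. Since $|\xi|/I_1=1+O(\e^2)$, the support properties follow.
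\end{proof}

\section{Growth of the Sobolev Norm}\label{sec:growth}

In this section we quantize $F$ and return to the nonlinear system. We denote by $\Pi_{\ge r}$ the projector on the frequencies $|j|\ge r$. We take $M\ge4s$. In view of \eqref{app}, we also take $M$ so large that $\|\delta\ut\|_{s'}\le\e^5$, where $s'\ge s$ is an index such that $\|u\|_{s'}$ controls the norm of $\cT(u)^{-1}:H^s_0\to X^s$.

\subsection{An accelerated linear solution}

\begin{proposition}\label{prop:packet}
In the setting of Proposition \ref{prop:F}, assume that $\ub$ solves \eqref{WW} with $\ub(0)=\ua(0)$. Then $\pa_t\dot u=\di\cX(\ub)\dot u$ has a smooth solution such that
\[
\|\dot u(0)\|_0\lesssim1,\qquad\|\dot u(0)\|_s\lesssim\lambda^s,\qquad\|\Pi_{\ge\Gamma^n\lambda/2}\,\dot u(T)\|_0\gtrsim1,
\]
with constants independent of $n$.
\end{proposition}

\begin{proof}
We extend $S=S(\ub)$ and $R=R(\ub)$ by zero on the constants. Let $U(t)$ be the unitary propagator of $\ii\pa_tv=Sv$, and set $v^k(t):=\Op_\lambda(F(t))U(t)e_k$. Between the jumps,
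\[
\pa_tv^k+\ii Sv^k=\big(\Op_\lambda(\pa_tF)+\ii[S,\Op_\lambda(F)]\big)U(t)e_k.
\]
By Proposition \ref{prop:lin} and Lemma \ref{lem:HS}$(ii)$, the operator in parentheses equals $\Op_\lambda(\mathcal R)$, up to an error of Hilbert-Schmidt norm $\lesssim\e^{-C}\lambda^{3/4}$. The same bound holds for $\bar R\Op_\lambda(F)$. By Lemma \ref{lem:HS}$(i)$ and Proposition \ref{prop:F}, the operator $\Op_\lambda(\mathcal R)$ and the jumps of $\Op_\lambda(F)$ have Hilbert-Schmidt norm $\lesssim\e^5\lambda^{7/8}$. Similarly,
\[
\sum_k\|v^k(t)\|_{L^2}^2=(1+o(1))\lambda^{7/4}\qquad\text{for }t=0\text{ and }t=T.
\]

Let $\mathcal S$ be the solution operator of \eqref{lin} from time $0$ to time $T$. Let $v^k_{\rm in}$ be the projection of $v^k(0)$ on $0<|j|\le4\lambda$, and let $v^k_{\rm out}:=\Pi_{\ge\Gamma^n\lambda/2}v^k(T)$. By Lemma \ref{lem:HS}$(ii)$, the parts removed by these projections are $\lesssim\e^{-C}\lambda^{3/4}$ in $\ell^2_kL^2$. Duhamel's formula, Proposition \ref{prop:L2} and Minkowski's inequality give
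\[
\Big(\sum_k\|\mathcal Sv^k_{\rm in}-v^k_{\rm out}\|_{L^2}^2\Big)^{1/2}\lesssim\e^{-1}T_\e\,\e^5\lambda^{7/8}\le\e\lambda^{7/8}.
\]
Comparing the three sums, we find an index $k$ such that
\[
\|v^k_{\rm in}\|_{L^2}^2+400\,\|\mathcal Sv^k_{\rm in}-v^k_{\rm out}\|_{L^2}^2<4\,\|v^k_{\rm out}\|_{L^2}^2.
\]
In particular $v^k_{\rm in}\ne0$. We take $\dot u(0):=\cT(\ub(0))^{-1}v^k_{\rm in}/\|v^k_{\rm in}\|_{L^2}$. The first two bounds follow from the choice of $s'$. The third holds because $\cT(\ub(T))=\cT(0)+O(\e)$ as a map from $X^0$ to $L^2$, and $\cT(0)$ commutes with the projector.
\end{proof}

\subsection{Main bootstrap and proof of Theorem \ref{thm:main}}

Fix $C_*\ge1$ such that $\|\ua(t)\|_s\le\frac12C_*\e$ for all $t$, and such that $\|\dot u(0)\|_s\le\frac12C_*\lambda^s$ in Proposition \ref{prop:packet}. It suffices to prove \eqref{main} with $C_*\e$ in place of $\e$.

Let $C_1$ be a large constant depending on $s$ and $\kappa$. Let $n$ be the least integer such that $\Gamma^{ns}\ge C_1K$, and put $T:=nT_0$. Since $\Gamma-1\sim\e^2$ and $2\le K\le\e^{-2}$, for small $\e$ we have
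\[
T\lesssim\e^{-2}\log K,\qquad T\le T_\e,\qquad\Gamma^n\le\e^{-1}.
\]
We exhibit two solutions and show that one of them reaches the size $KC_*\e$ in $X^s$ by time $T$.

We shall use the following comparison twice. Let $\tilde u(t)$ satisfy $\|\tilde u\|_s\lesssim\e^{-1}$ and $\|\tilde u\|_0\le\alpha\le\lambda^{-15/16}$ on an interval $[0,T']\subset[0,T]$. Since $s\ge32\sigma$ and $M\ge4s$, interpolation gives
\begin{equation}\label{interp}
\|\tilde u\|_\sigma\lesssim\e^{-1}\alpha^{31/32},\qquad\|\tilde u\|_\sigma\le\lambda^{-7/8},\qquad\|\tilde u\|_{s-1}\le\e^2.
\end{equation}
Suppose that $\ub$ is a solution as in Proposition \ref{prop:L2}, and that $\ub+\tilde u$ solves \eqref{WW} up to an error of size $\mathsf r$ in $X^0$. Let $\tilde u_{\rm lin}$ solve the linearized system along $\ub$, with datum $\tilde u(0)$. The Taylor remainder of $\cX$ is $\lesssim\|\tilde u\|_\sigma^2$ in $X^0$. Hence Duhamel's formula and Proposition \ref{prop:L2} give
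\begin{equation}\label{duh}
\|\tilde u-\tilde u_{\rm lin}\|_0\lesssim\e^{-6}\big(\alpha^{31/16}+\mathsf r\big)\qquad\text{on }[0,T'].
\end{equation}

\smallskip
\noindent{\bf The background.} Let $\ub$ be the solution with datum $\ua(0)$. Let $T'\le T$ be the largest time up to which
\[
\|\ub\|_s\le KC_*\e,\qquad\|\ua-\ub\|_0\le\lambda^{-15/16}.
\]
We apply \eqref{interp} to $\tilde u=\ua-\ub$. It shows that $\ub$ stays small in $X^\sigma$, so it exists beyond $T'$, and that Proposition \ref{prop:L2} applies. By \eqref{app} and \eqref{duh}, $\|\ua-\ub\|_0\lesssim\e^{-C}\lambda^{-1}$. Thus the second inequality above is strict. If $\|\ub(T')\|_s=KC_*\e$, then $\ub$ on $[0,T']$ is the required solution, by the last bound in \eqref{interp}. Otherwise $T'=T$, and Proposition \ref{prop:packet} provides a linear solution $\dot u$.

\smallskip
\noindent{\bf The background with the packet.} Let $u$ be the solution with datum $\ub(0)+\e\lambda^{-s}\dot u(0)$. Then $\|u(0)\|_s\le C_*\e$. Let $T''\le T$ be the largest time up to which
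\[
\|u\|_s\le KC_*\e,\qquad\|u-\ub\|_0\le\e^{-1}\lambda^{-s}.
\]
By \eqref{duh} with $\tilde u=u-\ub$ and $\mathsf r=0$,
\begin{equation}\label{last}
\|u-\ub-\e\lambda^{-s}\dot u\|_0\le\e^2\lambda^{-s}\qquad\text{on }[0,T''].
\end{equation}
Proposition \ref{prop:L2} gives $\|\dot u\|_0\lesssim\e^{-1}$, so $\|u-\ub\|_0\lesssim\lambda^{-s}$. Again the second inequality is strict.

Suppose that $T''=T$. Then \eqref{last} and Proposition \ref{prop:packet} give
\[
2KC_*\e\ge\|u(T)-\ub(T)\|_s\ge\Big(\frac{\Gamma^n\lambda}2\Big)^s\big\|\Pi_{\ge\Gamma^n\lambda/2}\big(u(T)-\ub(T)\big)\big\|_0\ge c\,\Gamma^{ns}\e\ge c\,C_1K\e,
\]
where $c>0$ does not depend on $C_1$. This is false if $C_1>2C_*/c$. Hence $T''<T$, and therefore $\|u(T'')\|_s=KC_*\e$. By \eqref{interp}, $\|u\|_{s-1}\le\frac12C_*\e+2\e^2\le C_*\e$ on $[0,T'']$. So $u$ on $[0,T'']$ has all the required properties, and Theorem \ref{thm:main} is proved.\qed

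\end{document}
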